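\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}
\newtheorem{hyp}{Assumption}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Ee}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[An h-principle for mean-field games]{An h-Principle and Sharp Uniqueness Classes for Second-Order Mean-Field Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
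We show that the equations of a monotone second-order mean-field game, understood in the sense of distributions, place essentially no constraint on the density. Let the Hamiltonian grow like $|p|^\gamma$, and let $N=d$ in the stationary case and $N=d+2$ in the time-dependent case. If $\gamma>N/(N-1)$, every smooth positive probability density compatible with the initial datum is a strong $L^r$ limit of densities of distributional solutions, for every finite $r$. This holds for smooth data and strictly monotone systems, including those that have a classical solution. For time-dependent separable models with $\gamma>2$, the solutions can be chosen with finite energy and continuous value function. The result is sharp in two ways. In the standard monotone models, uniqueness holds if $\gamma<N/(N-1)$. It also holds among bounded densities, whereas our densities can satisfy any prescribed finite Orlicz condition. For the quadratic Hamiltonian with logarithmic coupling, we determine, up to an endpoint, the exponents for which $m\in L^r$ and $Du\in L^q$ imply uniqueness among densities bounded away from zero.
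\end{abstract}

\maketitle

\section{Introduction}

Mean-field games (MFGs), introduced in \cite{LL,HMC}, describe equilibria of large populations by a Hamilton--Jacobi equation for a value function $u$ coupled with a Fokker--Planck equation for a density $m$. The Lasry--Lions monotonicity condition makes classical solutions unique. For local couplings, much of the existence theory produces less regular solutions, and their uniqueness is a separate problem. Ferreira, Gomes, and Majrashi \cite{FGM}, extending \cite{FGV}, proved that a solution of the associated Minty variational inequality coincides with any distributional solution that satisfies suitable integrability, positivity, and coercivity conditions.

Here, we ask whether the MFG system itself, read in the sense of distributions, determines the equilibrium. We prove that it does not: above a critical growth exponent, the densities of distributional solutions approximate every admissible density. We also locate the thresholds at which uniqueness returns.

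\subsection{Stationary Framework}
Throughout, $H\in C^\infty(\Tt^d\times\Rr^d\times(0,\infty))$ grows like $|p|^\gamma$ with $\gamma>1$; see Section~\ref{sec:ass}. The following problem is that of \cite{FGM} with unit diffusion.

\begin{problem}\label{P1}
Let $d\ge2$. Find $m>0$ and $u$ on $\Omega=\Tt^d$ such that
\[
\begin{cases}
u-\Delta u+H(x,Du,m)=0,\\
m-\Delta m-\div(mD_pH(x,Du,m))=1.
\end{cases}
\]
\end{problem}

\begin{definition}\label{def:S}
A pair $(m,u)\in L^1(\Omega)\times L^1(\Omega)$ is a \emph{distributional solution} to Problem~\ref{P1} if $m>0$ a.e., $Du\in L^\gamma(\Omega)$, both $H(\cdot,Du,m)$ and $mD_pH(\cdot,Du,m)$ are integrable, and both equations hold in the sense of distributions.
\end{definition}

When $m$ is also a Sobolev function, such a pair is called a \emph{strong solution} in \cite{FGM}. There, \emph{weak solution} refers to the Minty inequality, for which existence was proved in \cite{FG}. For classical solutions, see \cite{GPV}.

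\subsection{Time-dependent Framework}

\begin{problem}\label{P2}
Let $d\ge1$, $T>0$, and $m_0,u_T\in C^\infty(\Tt^d)$, with $m_0>0$ and $\int_{\Tt^d}m_0=1$. Find $m>0$ and $u$ on $\Omega=\Tt^d\times(0,T)$ such that
\[
\begin{cases}
-u_t-\Delta u+H(x,Du,m)=0,\\
m_t-\Delta m-\div(mD_pH(x,Du,m))=0,\\
m(\cdot,0)=m_0,\quad u(\cdot,T)=u_T.
\end{cases}
\]
\end{problem}

Distributional solutions are defined as in Definition~\ref{def:S}, with the data imposed weakly. That is, the first equation is tested with smooth functions vanishing at $t=0$, and the second with smooth functions vanishing at $t=T$.

Classical solutions exist for purely quadratic Hamiltonians \cite{CLLP} and under growth restrictions on the coupling \cite{GPV,CG2}. Minty solutions are constructed in \cite{FGT}. For separable Hamiltonians of at most quadratic growth, Porretta \cite{Po} proved uniqueness in a class of distributional solutions with $m|D_pH|^2\in L^1$. For general growth, Cardaliaguet, Graber, Porretta, and Tonon \cite{CGPT} proved uniqueness for a notion of solution whose definition includes an energy identity.

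\subsection{Main Results}
Set $N=d$ for Problem~\ref{P1} and $N=d+2$ for Problem~\ref{P2}. We call $\bar m\in C^\infty(\overline\Omega)$ an \emph{admissible density} if it is positive and $\int_{\Tt^d}\bar m\,dx=1$. For Problem~\ref{P2}, we require this at every time, together with $\bar m(\cdot,0)=m_0$. The model to keep in mind is
\begin{equation}\label{model}
H(x,p,m)=\tfrac1\gamma(1+|p|^2)^{\gamma/2}-f(x,m),\qquad f \text{ smooth and strictly increasing in } m,
\end{equation}
which satisfies all the assumptions below.

\medskip
\noindent\textbf{An h-principle for stationary and time-dependent MFGs.}
Our main result allows non-separable Hamiltonians and arbitrary growth in $m$.

\begin{theorem}\label{T1}
Consider Problem~\ref{P1} or Problem~\ref{P2}. Suppose that Assumptions~\ref{A1} and~\ref{A2} hold and that $\gamma>N/(N-1)$. Let $\bar m$ be an admissible density, let $1\le r<\infty$ and $\eps>0$, and let $\Psi:(0,\infty)\to\Rr$ be continuous. Then there is a distributional solution $(m,u)$ such that
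\[
\|m-\bar m\|_{L^r(\Omega)}<\eps\qquad\text{and}\qquad m,\ 1/m,\ \Psi(m)\in L^s(\Omega)\quad\text{for all } s<\infty .
\]
If $\gamma>2$, then $u\in C(\overline\Omega)$. For Problem~\ref{P1}, $m\in W^{1,s}(\Tt^d)$ for all $s<\gamma'$.
\end{theorem}

In particular, the stationary solutions are strong solutions in the sense of \cite{FGM}, and there are infinitely many of them.

\medskip
\noindent\textbf{Finite energy does not restore uniqueness in the superquadratic case.}
The basic a priori estimate for \eqref{model} bounds $\int m|Du|^\gamma$. For $\gamma\le2$, this gives the integrability used in \cite{Po}. For $\gamma>2$, it does not prevent the behavior in Theorem~\ref{T1}.

\begin{theorem}\label{T2}
In Theorem~\ref{T1}, consider Problem~\ref{P2} with $H=h(p)-f(x,m)$ and $\gamma>2$. Then the solution can be chosen so that, in addition, $m|Du|^\gamma\in L^1(\Omega)$.
\end{theorem}

Thus, the energy identity cannot be dropped from the definition in \cite{CGPT}, even if the diffusion is the Laplacian and the Hamilton--Jacobi equation holds with equality.

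\medskip
\noindent\textbf{Uniqueness on the other side of the thresholds.}
The next result follows from the Lasry--Lions argument and a standard bootstrap. We include it to show that Theorem~\ref{T1} is sharp, both in $\gamma$ and in the integrability of $m$.

\begin{theorem}\label{T3}
Consider Problem~\ref{P1} or Problem~\ref{P2}, and suppose that Assumption~\ref{A3} holds.
\begin{enumerate}
\item[(a)] Let $1<r\le\infty$ and $1<q<\infty$. At most one distributional solution satisfies
\[
m\in L^r,\qquad H(\cdot,Du,m)\in L^{r'},\qquad Du\in L^q,\qquad mD_pH(\cdot,Du,m)\in L^{q'}.
\]
\item[(b)] Suppose also that $|D_pH|\le\Lambda(1+|p|^{\gamma-1})$. Then at most one distributional solution has a bounded density. Moreover, the density is bounded whenever $Du\in L^q$ for some $q>N(\gamma-1)$. In particular, if $\gamma<N/(N-1)$, there is at most one distributional solution.
\end{enumerate}
\end{theorem}

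\noindent\textbf{The sharp uniqueness class for the quadratic Hamiltonian.}
The duality between $m\in L^r$ and $H\in L^{r'}$ in Theorem~\ref{T3}(a) is also assumed in \cite{FGM}. For the quadratic logarithmic model, it is optimal whenever $q<d+2$.

\begin{theorem}\label{T4}
Consider Problem~\ref{P2} with $H=\frac12|p|^2-\log m$, $m_0=1$, and $u_T=0$. For $1<r<\infty$ and $2\le q<\infty$, let $\mathcal C_{r,q}$ be the set of distributional solutions with $m\in L^r$, $1/m\in L^\infty$, and $Du\in L^q$.
\begin{enumerate}
\item[(a)] If $\frac1r+\frac2q\le1$ or $q>d+2$, then $\mathcal C_{r,q}=\{(1,0)\}$.
\item[(b)] If $\frac1r+\frac2q>1$ and $q<d+2$, then, for all sufficiently small $T$, the set $\mathcal C_{r,q}$ also contains a solution with unbounded density.
\end{enumerate}
\end{theorem}

We do not settle the endpoint $\gamma=N/(N-1)$, nor the endpoint $q=d+2$ when $\frac1r+\frac2q>1$.

\begin{remark}
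Suppose that $\gamma>2$ and that a weak--strong uniqueness theorem of \cite{FGM} applies to a classical solution. The solutions in Theorems~\ref{T1} and~\ref{T2} have the integrability required there of a weak solution. Hence, each one that differs from the classical solution violates the Minty inequality. That inequality is therefore a selection principle, like an entropy condition, and does not follow from the equations.
\end{remark}

The earlier non-uniqueness examples for MFGs that we know of use non-monotone couplings \cite{BF}, vacuum in first-order models \cite{GNP}, or singular data \cite{GM}. For the viscous Hamilton--Jacobi equation alone, non-uniqueness of distributional solutions and the role of the exponent $N/(N-1)$ are well known \cite{BSW,BP,CG1}. In the quadratic case, the extra solutions correspond to singular measures \cite{ADP1,ADP2}, an idea that we use for Theorem~\ref{T4}. The difficulty for the system is that a singularity of $u$ creates a singular drift, for which the Fokker--Planck equation must still hold without sources or sinks.

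Our iteration on subsolutions follows the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. Concentrated perturbations in such schemes appear in \cite{BV,MS,BCD}, and concentration in time appears in \cite{CL}. See also \cite{CT} for the $p$-Laplace equation and \cite{Lu} for nonlinear Fokker--Planck equations. In our setting, the drift cannot be chosen freely, because it is determined by $Du$. We instead replace part of the error in the Hamilton--Jacobi equation by an array of tall, narrow bumps, reminiscent of \cite{CM}. The gradient term absorbs a fixed fraction of their mass. The drift they create is small in a scale-invariant sense, so the density changes appreciably only on a small set.

Section~\ref{sec:pre} contains the assumptions and two lemmas. Theorems~\ref{T1}, \ref{T2}, \ref{T3}, and~\ref{T4} are proved in Sections~\ref{sec:h}, \ref{sec:en}, \ref{sec:un}, and~\ref{sec:quad}, respectively.

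\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
To treat both problems together, set $\Phi(x,p,m)=mD_pH(x,p,m)$ and
\[
\begin{array}{llllll}
P=1-\Delta,&P^*=1-\Delta,&\iota=1,&z=x,&|z|=|x|&\text{for Problem~\ref{P1}},\\
P=-\partial_t-\Delta,&P^*=\partial_t-\Delta,&\iota=0,&z=(x,t),&|z|=(|x|^4+t^2)^{1/4}&\text{for Problem~\ref{P2}}.
\end{array}
\]
The system then reads
\begin{equation}\label{sys}
Pu+H(x,Du,m)=0,\qquad P^*m-\div\Phi(x,Du,m)=\iota .
\end{equation}
We write $\jp z=(1+|z|^4)^{1/4}$, and $z/\rho$ stands for $x/\rho$ or $(x/\rho,t/\rho^2)$. A ball of radius $\rho$ has measure at most $C\rho^N$. For Problem~\ref{P2}, the inverses of $P$ and $P^*$ are taken with zero terminal and initial data, respectively.

Conjugate exponents carry a prime. Note that $(\gamma-1)(\gamma'-1)=1$, and that $\gamma>N/(N-1)$ is equivalent to $\gamma'<N$. Integrals and norms are over $\Omega$ unless indicated. We set $\|\cdot\|_*=\|\cdot\|_\infty$ if $\gamma>2$, and $\|\cdot\|_*=\|\cdot\|_1$ otherwise.

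Constants $c,C>0$ depend only on $d$, $T$, and the structural constants of $H$. Constants $K$ may also depend on the smooth functions being perturbed. This distinction is essential for the iteration.

\subsection{Main Assumptions}\label{sec:ass}

\begin{hyp}\label{A1}
There are $\gamma>1$, $\Lambda\ge1$, and a continuous function $G:(0,\infty)\to[1,\infty)$ such that
\[
\Lambda^{-1}|p|^\gamma-G(m)\le H(x,p,m)\le\Lambda|p|^\gamma+G(m),\qquad |D_pH(x,p,m)|\le\Lambda|p|^{\gamma-1}+G(m).
\]
\end{hyp}

The next assumption provides the starting point of the iteration. It is also used in Section~\ref{sec:en}.

\begin{hyp}\label{A2}
For each compact set $J\subset(0,\infty)$, there is $\Lambda_J$ such that, for $m\in J$,
\[
\Lambda_J^{-1}(1+|p|)^{\gamma-2}I\le D^2_{pp}H\le\Lambda_J(1+|p|)^{\gamma-2}I,\qquad |D^2_{px}H|+|D^2_{pm}H|\le\Lambda_J(1+|p|)^{\gamma-1}.
\]
\end{hyp}

Strict monotonicity is needed only for uniqueness.

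\begin{hyp}\label{A3}
For all $x\in\Tt^d$ and all $(p_1,m_1)\ne(p_2,m_2)$,
\[
\big(\Phi(x,p_1,m_1)-\Phi(x,p_2,m_2)\big)\cdot(p_1-p_2)-\big(H(x,p_1,m_1)-H(x,p_2,m_2)\big)(m_1-m_2)>0.
\]
\end{hyp}

\subsection{Perturbation of the Fokker--Planck equation}
The inverse of $P$ is convolution with a kernel $\Gamma$, which is either the Green function of $1-\Delta$ on $\Tt^d$ or the backward heat kernel. The inverse of $P^*$ has kernel $\Gamma(-z)$. We have $\Gamma\in L^{s'}$ for $s>N/2$, $|D\Gamma(z)|\le C_0|z|^{1-N}$, and
\begin{equation}\label{ker}
|\Gamma(z)-\Gamma(z')|+|z|\,|D\Gamma(z)-D\Gamma(z')|\le C|z-z'|\,|z|^{1-N}\qquad\text{if } 2|z-z'|\le|z|.
\end{equation}
Set $\Ii F(z)=C_0\int|z-z'|^{1-N}|F(z')|\,dz'$. Then $|DP^{-1}F|\le\Ii F$, $|(P^*)^{-1}\div F|\le\Ii F$, and $\|\Ii F\|_\infty\le C\|F\|_{2N}$. On the whole space, we use the elementary bound
\begin{equation}\label{conv}
\int|z-z'|^{1-N}\jp{z'}^{-s}\,dz'\le C_s\jp z^{1-\min\{s,N\}},\qquad s>1,\ s\ne N.
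\end{equation}

\begin{lemma}\label{L:FP}
Let $m,u\in C^\infty(\overline\Omega)$, with $m>0$, satisfy the second equation in \eqref{sys}. There is $K$ with the following property. For $v\in C^\infty(\overline\Omega)$, set
\begin{equation}\label{R}
R(z)=\max_{|s-m(z)|\le m(z)/2}|\Phi(x,Du+Dv,s)-\Phi(x,Du,s)|,\qquad B=\Ii R+K\|\Ii R\|_{2N}.
\end{equation}
If $B\le m/2$ in $\overline\Omega$, there is $\tilde m\in C^\infty(\overline\Omega)$ with $|\tilde m-m|\le B$ and $P^*\tilde m-\div\Phi(x,Du+Dv,\tilde m)=\iota$. For Problem~\ref{P2}, $\tilde m(\cdot,0)=m(\cdot,0)$.
\end{lemma}

\begin{proof}
First, consider the linear problem $\delta=(P^*)^{-1}\div(\beta\delta+F)$, with $\beta$ and $F$ bounded. We claim that it has a unique bounded solution and that
\begin{equation}\label{lin}
\|\delta\|_\infty\le K\|F\|_{2N},
\end{equation}
where $K$ depends only on a bound for $\|\beta\|_\infty$. By the maximum principle and $L^s$ regularity, the adjoint problem $P\varphi+\beta\cdot D\varphi=\psi$ has a solution with $\|D\varphi\|_\infty\le K\|\psi\|_\infty$. Hence, $\|\delta\|_1\le K\|F\|_1$ by duality. Also, $\|\delta\|_\infty\le K\|\delta\|_{2N}+C\|F\|_{2N}$. Interpolation gives \eqref{lin}, and the Fredholm alternative gives existence.

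Let $\mathcal K=\{\mu\in C(\overline\Omega):|\mu-m|\le m/2\}$. For $\mu\in\mathcal K$, set
\[
\beta_\mu=\int_0^1D_m\Phi(x,Du,m+s(\mu-m))\,ds,\qquad R_\mu=\Phi(x,Du+Dv,\mu)-\Phi(x,Du,\mu).
\]
Then $|\beta_\mu|\le K$ and $|R_\mu|\le R$. Let $\delta$ solve the linear problem with $\beta=\beta_\mu$ and $F=R_\mu$. The function $\delta_1=(P^*)^{-1}\div R_\mu$ satisfies $|\delta_1|\le\Ii R$, and $\delta-\delta_1$ solves the linear problem with $F=\beta_\mu\delta_1$. By \eqref{lin}, $|\delta|\le B$ for a suitable $K$.

Thus, $\mu\mapsto m+\delta$ maps $\mathcal K$ into itself. The functions $\delta$ are uniformly H\"older continuous, so the map is compact, and it is continuous by uniqueness for the linear problem. Schauder's theorem gives a fixed point $\tilde m$. It solves the required equation and is smooth by Schauder estimates.
\end{proof}

\subsection{Subsolutions}

\begin{definition}
A \emph{strict subsolution} is a pair $m,u\in C^\infty(\overline\Omega)$, with $m>0$, that satisfies the second equation in \eqref{sys} and the initial and terminal conditions, if any, and whose \emph{defect}
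\[
E=-Pu-H(x,Du,m)
\]
is positive in $\overline\Omega$.
\end{definition}

\begin{lemma}\label{L:sub}
Under Assumptions~\ref{A1} and~\ref{A2}, every admissible density is a uniform limit of densities of strict subsolutions.
\end{lemma}

\begin{proof}
Let $\bar m$ be admissible. At each time, $P^*\bar m-\iota$ has mean zero on $\Tt^d$. Let $\bar u$ minimize the strictly convex, coercive functional
\[
\int_{\Tt^d}\big[\bar mH(x,D\bar u,\bar m)+(P^*\bar m-\iota)\bar u\big]\,dx
\]
over functions of mean zero in $W^{1,\gamma}(\Tt^d)$. Then $\div\Phi(x,D\bar u,\bar m)=P^*\bar m-\iota$. This is a scalar equation with smooth data satisfying the natural ellipticity and growth conditions in Assumption~\ref{A2}. Minimizers of such problems are smooth \cite[Chapters 4 and 5]{LU}. The implicit function theorem then shows that $\bar u$ depends smoothly on $t$.

For Problem~\ref{P1}, $(\bar m,\bar u-L)$ is a strict subsolution if $L$ is large.

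For Problem~\ref{P2}, take a smooth function $\zeta:[0,T]\to[0,1]$ with $\zeta(T)=1$ and $\zeta=0$ on $[0,T-\eta]$. Apply Lemma~\ref{L:FP} to $(\bar m,\bar u)$ with $v=\zeta(t)(u_T-\bar u(\cdot,T))$. Here, $R\le K\mathbf 1_{\{t>T-\eta\}}$ with $K$ independent of $\eta$, so $\Ii R\le K\sqrt\eta$. For small $\eta$, we obtain $\tilde m$ with $|\tilde m-\bar m|\le K\sqrt\eta$. The pair $(\tilde m,\bar u+v-L(T-t))$ is a strict subsolution if $L$ is large.
\end{proof}

\section{Proof of the h-Principle}\label{sec:h}

The following proposition removes a fixed fraction of the defect. Its constants do not depend on the subsolution.

\begin{proposition}\label{Prop}
Suppose that Assumption~\ref{A1} holds and that $\gamma>N/(N-1)$. There are $c\in(0,1)$ and $C$, depending only on $d,T,\gamma,\Lambda$, with the following property. Let $(m,u)$ be a strict subsolution with defect $E$, and let $F\in C^\infty(\overline\Omega)$ satisfy $0<F\le E/2$. Then there are strict subsolutions $(m_\ell,u_\ell)$, with defects $E_\ell$, such that, along a sequence $\ell\to0$:
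\begin{enumerate}
\item[(i)] $|m_\ell-m|\le m/2$, $m_\ell\to m$ in measure, and $\|u_\ell-u\|_*\to0$;
\item[(ii)] $\limsup\int E_\ell\le\int E-c\int F$;
\item[(iii)] $\limsup\int\xi\,|Du_\ell-Du|^\gamma\le C\int\xi F$ for every nonnegative $\xi\in C(\overline\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Because $(N-1)(\gamma-1)>1$, we can fix exponents
\[
N<\sigma<(N-1)\gamma,\qquad 1<\nu<\min\{N,(N-1)(\gamma-1)\}.
\]
A number $\kappa\in(0,1)$ will be chosen in Steps 3 and 4, depending only on $d,T,\gamma,\Lambda$. Until then, $c$ and $C$ are independent of $\kappa$. The symbol $o(1)$ denotes quantities that tend to zero as $\ell\to0$, uniformly in $\overline\Omega$ and over all cells.

By Assumption~\ref{A1}, there are $C_1=2^\gamma\Lambda$ and $K_1\ge1$ such that
\begin{equation}\label{Hdiff}
C_1^{-1}|p|^\gamma-K_1\le H(x,Du+p,s)-H(x,Du,m)\le C_1|p|^\gamma+K_1
\end{equation}
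for all $p\in\Rr^d$ and $|s-m|\le m/2$.

\textbf{Step 1 (Concentrating the defect).}
For $\ell=1/n$, divide $\Omega$ into congruent cells $Q_j$ with centers $z_j$, side $\ell$, and, for Problem~\ref{P2}, duration $T\ell^2$. Fix a smooth cutoff $0\le\chi\le1$ that equals $1$ near the origin and is supported in the middle half of the centered cell with $\ell=1$. On $Q_j$, define
\[
\omega_j(z)=\Big\langle\frac{z-z_j}{\rho_j}\Big\rangle,\qquad \chi_j(z)=\chi\Big(\frac{z-z_j}{\ell}\Big),\qquad g=\kappa\rho_j^{-\gamma'}\omega_j^{-\sigma}\chi_j .
\]
For $0<\rho_j\le\ell$, the integral of $g$ over $Q_j$ is continuous in $\rho_j$ and comparable to $\kappa\rho_j^{N-\gamma'}$. Since $0<N-\gamma'<N$, for small $\ell$ we can choose $\rho_j$ so that
\begin{equation}\label{rho}
\int_{Q_j}g=\int_{Q_j}F,\qquad\text{and then}\qquad c\kappa\rho_j^{N-\gamma'}\le\int_{Q_j}F\le C\kappa\rho_j^{N-\gamma'}.
\end{equation}
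In particular, $\rho_j^{N-\gamma'}\le K\ell^N$ and $\rho_j/\ell=o(1)$. We set
\[
v=P^{-1}(F-g),\qquad u_\ell=u+v,\qquad U=\{g\ge4K_1\}.
\]
On $U\cap Q_j$, we have $|z-z_j|\le K\rho_j^{1-\gamma'/\sigma}$. Because $\sigma>N$, it follows that
\begin{equation}\label{U}
|U\cap Q_j|\le K\rho_j^{N-\gamma'}\rho_j^{\gamma'(1-N/\sigma)}=o(1)\,\ell^N.
\end{equation}

\textbf{Step 2 (Estimates for $v$).}
On each cell, $F-g$ has mean zero and $L^1$ norm at most $K\ell^N$. Let $z\in Q_j$. By \eqref{ker}, the cells with $|z_i-z_j|\ge C\ell$ contribute to $Dv(z)$ at most
\[
K\ell\sum_{i\ne j}\ell^N|z_i-z_j|^{-N}\le K\ell\log(1/\ell).
\]
Boundedly many cells remain. On them, $F$ contributes at most $K\ell$. So does the part of $g$ outside $Q_j$, since its support is at distance at least $c\ell$ from $z$. Applying \eqref{conv} to the part of $g$ in $Q_j$, we obtain
\begin{equation}\label{Dv}
|Dv|\le C\kappa\rho_j^{1-\gamma'}\omega_j^{1-N}+o(1)\qquad\text{on } Q_j.
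\end{equation}

Where $\chi_j<1$, we have $\omega_j\ge c\ell/\rho_j$, so the first term in \eqref{Dv} is at most $K\ell$. Where $\chi_j=1$, its $\gamma$-th power is at most $C\kappa^{\gamma-1}g$, because $\sigma<(N-1)\gamma$. Hence,
\begin{equation}\label{up}
|Dv|^\gamma\le C\kappa^{\gamma-1}g+o(1)\qquad\text{in }\Omega.
\end{equation}
Together with \eqref{rho}, this proves (iii).

At points outside $U$ where $\chi_j=1$, we have $\omega_j\ge K^{-1}\rho_j^{-\gamma'/\sigma}$. There, the first term in \eqref{Dv} is at most $K\rho_j^{1-\gamma'+(N-1)\gamma'/\sigma}$. This exponent is positive, again because $\sigma<(N-1)\gamma$. Combining the two cases,
\begin{equation}\label{off}
Dv=o(1)\quad\text{and}\quad\omega_j^{-1}=o(1)\qquad\text{outside } U.
\end{equation}

Next, we bound $Dv$ from below. Fix $\psi\in C_c^\infty(\{|z|<1\})$ with $\int\psi\,\partial_{x_1}\jp z^{-\sigma}\,dz=1$, and let $\psi_j(z)=\psi((z-z_j)/\rho_j)$. For small $\ell$, $\chi_j=1$ on the support of $\psi_j$. Differentiating $Pv=F-g$ in $x_1$ and testing with $\psi_j$ gives
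\[
\Big|\int v_{x_1}P^*\psi_j\Big|\ge\kappa\rho_j^{N-1-\gamma'}-K\rho_j^N\ge\tfrac12\kappa\rho_j^{N-1-\gamma'}.
\]
The function $P^*\psi_j$ is bounded by $C\rho_j^{-2}$ and supported in a ball of radius $\rho_j$. H\"older's inequality therefore yields $\int_{Q_j}|Dv|^\gamma\ge c\kappa^\gamma\rho_j^{N-\gamma'}$. Summing and using \eqref{rho},
\begin{equation}\label{low}
\int|Dv|^\gamma\ge c\kappa^{\gamma-1}\int F.
\end{equation}

Finally, $\|v\|_1\to0$, because $F-g$ is bounded in $L^1$ and has mean zero on each cell, and translations of $\Gamma$ are continuous in $L^1$. If $\gamma>2$, choose $s\in(N/2,N/\gamma')$. By \eqref{ker}, the distant cells contribute at most $K\ell$ to $v(z)$. Each remaining cell contributes at most $\|\Gamma\|_{s'}\|F-g\|_{L^s(Q_i)}$, which is $o(1)$ since $\int_{Q_i}g^s\le C\rho_i^{N-s\gamma'}$. Thus, $\|v\|_*\to0$ in all cases.

\textbf{Step 3 (Correcting the density).}
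Let $R$ be as in \eqref{R}. By Assumption~\ref{A1} and \eqref{off},
\[
R\le Cm|Dv|^{\gamma-1}+K\quad\text{in }\Omega,\qquad R=o(1)\quad\text{outside } U.
\]
We estimate $\Ii R(z)$ for $z\in Q_j$. The complement of $U$ contributes $o(1)$. By \eqref{up}, \eqref{U}, and H\"older's inequality,
\[
\int_{U\cap Q_i}R\le K|U\cap Q_i|^{1/\gamma}\ell^{N/\gamma'}+K|U\cap Q_i|=o(1)\,\ell^N .
\]
For $i\ne j$, the set $U\cap Q_i$ lies at distance at least $c|z_i-z_j|$ from $z$. These sets therefore contribute at most $o(1)\sum_{i\ne j}\ell^N|z_i-z_j|^{1-N}=o(1)$.

On $Q_j$ itself, $m\le2m(z)$ for small $\ell$, and \eqref{Dv} gives
\[
R\le C\kappa^{\gamma-1}m(z)\rho_j^{-1}\omega_j^{-\nu}+K.
\]
The constant term contributes at most $K\ell$. Using \eqref{conv} for the other term, we conclude that
\[
\Ii R\le C\kappa^{\gamma-1}m\,\omega_j^{1-\nu}+o(1)\qquad\text{on } Q_j.
\]
We require $C\kappa^{\gamma-1}\le1/4$. Then $\Ii R\le m/4+o(1)$ everywhere and, by \eqref{off}, $\Ii R=o(1)$ outside $U$. Since $|U|\to0$, we have $\|\Ii R\|_{2N}\to0$. For small $\ell$, Lemma~\ref{L:FP} provides a smooth solution $m_\ell$ of the Fokker--Planck equation associated with $u_\ell$, with
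\begin{equation}\label{ml}
|m_\ell-m|\le m/2\quad\text{in }\Omega,\qquad m_\ell-m=o(1)\quad\text{outside } U.
\end{equation}
This completes the proof of (i).

\textbf{Step 4 (The new defect).}
Set $Y=H(x,Du_\ell,m_\ell)-H(x,Du,m)$. Then
\[
E_\ell=E-F+g-Y.
\]
Outside $U$, \eqref{off} and \eqref{ml} give $Y=o(1)$, so $E_\ell\ge E/2-o(1)>0$. On $U$, we have $K_1\le g/4$, so \eqref{Hdiff} and \eqref{up} give
\[
Y\le C_1C\kappa^{\gamma-1}g+g/4+o(1).
\]
We now fix $\kappa$ so that also $C_1C\kappa^{\gamma-1}\le1/4$. Then $Y\le g$ on $U$ for small $\ell$, and $E_\ell>0$ there too. Hence, $(m_\ell,u_\ell)$ is a strict subsolution.

By \eqref{rho}, $\int E_\ell=\int E-\int Y$. By \eqref{Hdiff}, \eqref{U}, \eqref{off}, and \eqref{low},
\[
\int Y\ge C_1^{-1}\int_U|Dv|^\gamma-K_1|U|-o(1)\ge cC_1^{-1}\kappa^{\gamma-1}\int F-o(1).
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
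Let $\Theta(s)=(s,1/s,G(s),\Psi(s))$. By Lemma~\ref{L:sub}, there is a strict subsolution $(m_1,u_1)$ with $\|m_1-\bar m\|_r<\eps/2$.

Given a strict subsolution $(m_k,u_k)$ with defect $E_k$, apply Proposition~\ref{Prop} with $F=E_k/2$. The densities in (i) take values in a fixed compact subset of $(0,\infty)$ and converge in measure. Hence, their images under $\Theta$ converge in $L^s$ for every finite $s$. Taking $\ell$ small, we obtain a strict subsolution $(m_{k+1},u_{k+1})$ with
\begin{equation}\label{iter}
\begin{gathered}
\int E_{k+1}\le(1-c)\int E_k,\qquad\int|Du_{k+1}-Du_k|^\gamma\le C\int E_k,\\
\|u_{k+1}-u_k\|_*+\max_{1\le s\le r+k}\|\Theta(m_{k+1})-\Theta(m_k)\|_s\le2^{-k-1}\eps,
\end{gathered}
\end{equation}
where $c\in(0,1)$ and $C$ do not depend on $k$.

Thus, $E_k\to0$ geometrically in $L^1$. The sequences $u_k$, $Du_k$, and $\Theta(m_k)$ converge in $\|\cdot\|_*$, in $L^\gamma$, and in every $L^s$ with $s<\infty$, respectively. They also converge a.e. Let $(m,u)$ be the limit. Since $1/m_k$ converges as well, $m>0$ a.e. and $\Theta(m_k)\to\Theta(m)$. Moreover, $\|m-\bar m\|_r<\eps$.

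By Assumption~\ref{A1} and Vitali's theorem, $H(\cdot,Du_k,m_k)\to H(\cdot,Du,m)$ in $L^1$, and $\Phi(\cdot,Du_k,m_k)\to\Phi(\cdot,Du,m)$ in $L^s$ for $s<\gamma'$. Passing to the limit in the weak formulations shows that $(m,u)$ is a distributional solution.

If $\gamma>2$, then $u$ is a uniform limit of continuous functions. For Problem~\ref{P1}, the Calder\'on--Zygmund estimate for $m-\Delta m=1+\div\Phi$ gives $m\in W^{1,s}$ for $s<\gamma'$.
\end{proof}

\begin{remark}
Each pair $(m_k,u_k)$ is a classical solution of the system with $H$ replaced by $H+E_k$, and $\|E_k\|_1\to0$. Therefore, a residual that is small only in $L^1$ gives no information about the distance to a classical solution.
\end{remark}

\section{Proof of the h-Principle in the Finite-Energy Class}\label{sec:en}

In this section, we consider Problem~\ref{P2} with $H=h(p)-f(x,m)$ and $\gamma>2$, under Assumptions~\ref{A1} and~\ref{A2}. We write
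\[
\Ee(m,u)=\Big(\int m|Du|^\gamma\Big)^{1/\gamma}.
\]
By Proposition~\ref{Prop}(iii), the energy cost of one step is controlled by $\int mF$, while the gain in (ii) is proportional to $\int F$. We therefore move the defect to places where there are few agents. To do so, we collect the defect in short time windows, during which we drive the agents out of a fixed fraction of the torus. For $\gamma>2$, this costs arbitrarily little energy.

\begin{lemma}\label{L:gather}
There is $c_1>0$, depending only on $\gamma$, with the following property. Let $(m,u)$ be a strict subsolution with defect $E$, let $\Theta:(0,\infty)\to\Rr^4$ be continuous, and let $1\le s<\infty$ and $\eps>0$. Then there are a strict subsolution $(\hat m,\hat u)$, with defect $\hat E$, and a smooth function $0<F\le\hat E/2$ such that
\begin{gather}
\|\hat u-u\|_\infty+\|D\hat u-Du\|_\gamma+\|\Theta(\hat m)-\Theta(m)\|_s<\eps,\label{g1}\\
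\Ee(\hat m,\hat u)\le\Ee(m,u)+\eps,\qquad\int\hat E\le\int E+\eps,\label{g2}\\
\int F\ge c_1\int E,\qquad\int\hat mF<\eps.\label{g3}
\end{gather}
\end{lemma}

\begin{proof}
We use a large number $A\ge1$, a small time step $\delta=T/L$ with $L\in\mathbb N$, and a small $\ell=1/n$, chosen in this order. Constants $K$ are independent of all three. Constants $K'$ may depend on $A$ and $\delta$, but not on $\ell$.

\textbf{Step 1 (The perturbation).}
For $0\le k<L$, let $t_k=k\delta$ and $J_k(x)=\int_{t_k}^{t_k+\delta}E(x,t)\,dt$. Let $W=\bigcup_k(t_k,t_k+3\ell^2)$. Fix a nonnegative $\zeta\in C_c^\infty(1,2)$ with integral one, and $\theta\in C_c^\infty(0,3)$ with $0\le\theta\le1$ and $\theta=1$ on $[1,2]$. Define
\begin{gather*}
E^\sharp=\sum_kJ_k(x)\,\ell^{-2}\zeta\Big(\frac{t-t_k}{\ell^2}\Big),\qquad y=\int_t^T(E-E^\sharp)(x,t')\,dt',\\
w=A\ell^{2-\gamma'}\cos\Big(\frac{2\pi x_1}{\ell}\Big)\sum_k\theta\Big(\frac{t-t_k}{\ell^2}\Big),\qquad\hat u=u+y+w-\int_t^T\lambda(t')\,dt'.
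\end{gather*}
The smooth function $\lambda$ is chosen in Step 3; it does not affect $D\hat u$.

Since $y$ vanishes at each $t_k$ and at $T$, we have $\|y(\cdot,t)\|_{C^2}\le K\delta$. The function $w$ vanishes for $t\notin W$, and
\[
|Dw|\le CA\ell^{1-\gamma'},\qquad|D^2w|+|w_t|\le CA\ell^{-\gamma'}.
\]
Let $b=Dh(Du)$ and $\hat b=Dh(D\hat u)$. Let $\hat m$ solve the linear equation $\hat m_t-\Delta\hat m-\div(\hat m\hat b)=0$ with $\hat m(\cdot,0)=m_0$.

\textbf{Step 2 (The density changes little).}
For $t\notin W$, we have $|\hat b-b|\le K\delta$ and $|\div\hat b|\le K$. For $t\in W$, Assumptions~\ref{A1} and~\ref{A2} give $|\hat b|\le K'\ell^{-1}$ and $|\div\hat b|\le K'\ell^{-2}$. Thus, $\int_0^T\|\div\hat b(\cdot,t)\|_\infty\,dt\le K'$, and the maximum principle yields $1/K'\le\hat m\le K'$.

Set $e(t)=\|\hat m(\cdot,t)-m(\cdot,t)\|_\infty$. The flux difference $\hat m\hat b-mb$ is bounded by $K(e+\delta)$ outside $W$, and by $K'\ell^{-1}$ in $W$. By Duhamel's formula,
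\[
e(t)\le\int_0^t(t-t')^{-1/2}\big(Ke(t')+K\delta+K'\ell^{-1}\mathbf 1_W(t')\big)\,dt'.
\]
The singular Gronwall inequality gives $e\le K\delta+e_\ell$, where $e_\ell\ge0$ and $\int_0^Te_\ell\le K'\ell$. Hence, $e\le(K+1)\delta$ except on a set of times whose measure tends to zero with $\ell$. On that set, we use $1/K'\le\hat m\le K'$. It follows that, for every continuous $\Xi$ on $\Tt^d\times(0,\infty)$ and every finite $s\ge1$,
\begin{equation}\label{Xi}
\lim_{\delta\to0}\limsup_{\ell\to0}\int_0^T\|\Xi(\cdot,\hat m)-\Xi(\cdot,m)\|_{L^\infty(\Tt^d)}^s\,dt=0.
\end{equation}

\textbf{Step 3 (The defect).}
A direct computation gives $\hat E=E^\sharp+\lambda+Z$, where
\[
Z=\Delta y-Pw-h(D\hat u)+h(Du)+f(x,\hat m)-f(x,m).
\]
Choose $\lambda$ smooth with $\|Z(\cdot,t)\|_\infty<\lambda(t)<\|Z(\cdot,t)\|_\infty+\delta$. Then $\hat E>E^\sharp\ge0$, so $(\hat m,\hat u)$ is a strict subsolution. Moreover, $\int\hat E\le\int E+2\int_0^T\lambda$, and
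\begin{gather*}
\int_0^T\lambda\le K\delta+K'\ell^{2-\gamma'}+\int_0^T\|f(\cdot,\hat m)-f(\cdot,m)\|_{L^\infty(\Tt^d)}\,dt,\\
\|w\|_\infty+\int(1+\hat m)|Dw|^\gamma\le K'\ell^{2-\gamma'}.
\end{gather*}
Because $\gamma'<2$, these bounds and \eqref{Xi} imply \eqref{g1} and \eqref{g2}, for any fixed $A$, if $\delta$ and then $\ell$ are small. For the energy, we use the triangle inequality in $L^\gamma(\hat m\,dx\,dt)$ and the fact that $\hat m$ has unit mass at each time.

\textbf{Step 4 (The agents leave the slopes of $w$).}
On $I_k=(t_k+\ell^2,t_k+2\ell^2)$, the function $w$ does not depend on time. Testing the equation for $\hat m$ with $w$, and using again that $\hat m$ has unit mass,
\[
\int_{I_k}\!\int_{\Tt^d}\hat m\,\hat b\cdot Dw\le2\|w\|_\infty+\ell^2\|\Delta w\|_\infty\le CA\ell^{2-\gamma'}.
\]
Since $\gamma>2$, Assumption~\ref{A2} gives $(Dh(p+p')-Dh(p))\cdot p'\ge c|p'|^\gamma$. Hence, $\hat b\cdot Dw\ge c|Dw|^\gamma-K|Dw|$. The last term contributes at most $KA\ell^{3-\gamma'}$ to the integral. For small $\ell$, we obtain
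\begin{equation}\label{empty}
\ell^{-2}\int_{I_k}\!\int_{\Tt^d}\hat m\,|\sin(2\pi x_1/\ell)|^\gamma\le CA^{1-\gamma}.
\end{equation}

Fix an even integer $j\ge\gamma$, and set
\[
F=\tfrac12\sin^j(2\pi x_1/\ell)\,E^\sharp+\eta,
\]
where $0<\eta\le\frac12\min(\hat E-E^\sharp)$ and $\eta T<\eps/2$. Then $0<F\le\hat E/2$. Since $J_k\le K\delta$, \eqref{empty} gives $\int\hat mF\le KA^{1-\gamma}+\eta T$, which is less than $\eps$ if $A$ is large. Finally, $\int(F-\eta)\to\frac12a_j\int E$ as $\ell\to0$, where $a_j>0$ is the mean of $\sin^j$. Thus, \eqref{g3} holds with $c_1=a_j/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We modify the inductive step in the proof of Theorem~\ref{T1}. Apply Lemma~\ref{L:gather} to $(m_k,u_k)$, with $s=r+k$ and a tolerance $\eps_k$. Then apply Proposition~\ref{Prop} to the resulting pair $(\hat m,\hat u)$ and function $F$.

By \eqref{g1}--\eqref{g3}, if $\eps_k$ and then $\ell$ are small, the new subsolution satisfies \eqref{iter} with constants independent of $k$. Using (i), and (iii) with $\xi=\hat m$, we also obtain
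\[
\limsup_{\ell\to0}\Ee(m_\ell,u_\ell)\le\Ee(\hat m,\hat u)+\Big(C\int\hat mF\Big)^{1/\gamma}\le\Ee(m_k,u_k)+\eps_k+(C\eps_k)^{1/\gamma}.
\]
We may therefore require $\Ee(m_{k+1},u_{k+1})\le\Ee(m_k,u_k)+2^{-k}$. The iteration converges as before, and Fatou's lemma gives $\Ee(m,u)\le\Ee(m_1,u_1)+1$.
\end{proof}

\section{Proof of Uniqueness}\label{sec:un}

\begin{proof}[Proof of Theorem~\ref{T3}]
\textbf{Step 1 (Dual integrability).}
Consider two solutions as in (a). Denote the differences of their densities, value functions, Hamiltonians, and fluxes by $\tilde m$, $\tilde u$, $\tilde H$, and $\tilde\Phi$. Mollifying in $x$ gives
\[
P\tilde u_\eta=-\tilde H_\eta,\qquad P^*\tilde m_\eta=\div\tilde\Phi_\eta.
\]
For Problem~\ref{P2}, $\tilde u_\eta$ and $\tilde m_\eta$ belong to $W^{1,1}(0,T;C^2(\Tt^d))$ and vanish at $t=T$ and $t=0$, respectively. In both problems, therefore, $\int\tilde m_\eta P\tilde u_\eta=\int\tilde u_\eta P^*\tilde m_\eta$. That is,
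\[
\int\big(\tilde\Phi_\eta\cdot D\tilde u_\eta-\tilde H_\eta\tilde m_\eta\big)=0.
\]
The integrability in (a) allows us to let $\eta\to0$. For $r=\infty$, we use that $\tilde m_\eta$ is bounded and converges a.e. By Assumption~\ref{A3}, $\tilde m=0$ and $D\tilde u=0$. Then $P\tilde u=0$, so $\tilde u=0$.

\textbf{Step 2 (Bounded densities).}
Under the hypothesis in (b), a solution with bounded density satisfies the conditions in (a) with $r=\infty$ and $q=\gamma$. This proves the first assertion.

Now suppose that $Du\in L^q$ with $q>N(\gamma-1)$. Then $b=D_pH(\cdot,Du,m)\in L^a$ for some $a>N$. The Fokker--Planck equation gives $m\le K+\Ii(m|b|)$. By Young's inequality, $\Ii$ maps $L^{s_1}$ to $L^{s_2}$ whenever $1/s_1-1/s_2<1/N$. Since $mb\in L^1$, we obtain $m\in L^s$ for all $s<N/(N-1)$. We can choose such an $s$ with $1/s+1/a<1$.

Each further application of the inequality decreases $1/s$ by any amount smaller than $1/N-1/a$. After finitely many steps, $m\in L^\infty$. If $\gamma<N/(N-1)$, this argument applies with $q=\gamma$.
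\end{proof}

\section{The Sharp Uniqueness Class for the Quadratic Hamiltonian}\label{sec:quad}

We use the Hopf--Cole variables $w=e^{-u/2}$ and $\varphi=m/w$, as in \cite{CLLP}. We place a singular source in each of the two resulting equations at the same time, and we match the sources so that they cancel in the equation for $m$. In this section, constants may depend on $d$, $r$, and $q$, but not on $T\le1$.

\begin{proof}[Proof of Theorem~\ref{T4}]
If $q>d+2$, part (a) follows from Theorem~\ref{T3}(b). If $1/r+2/q\le1$, every element of $\mathcal C_{r,q}$ satisfies $|Du|^2,\log m\in L^{r'}$ and $mDu\in L^{q'}$, so Theorem~\ref{T3}(a) applies.

For (b), choose $s$ with $q-2<s<\min\{d,2/(r-1)\}$. Let $\mu$ be the product of $d$ self-similar Cantor probability measures, each of dimension $1-s/d$. Then $\mu(B_\rho)\le C\rho^{d-s}$ for every ball, and the $\rho$-neighborhood $S_\rho$ of the support of $\mu$ satisfies $|S_\rho|\le C\rho^s$. Let $\mathsf p_t$ be the heat kernel on $\Tt^d$, and set
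\[
t_0=T/2,\qquad\tau=|t-t_0|,\qquad k(x,t)=T^{s/2}(\mathsf p_\tau*\mu)(x)\le C(T/\tau)^{s/2}.
\]

\textbf{Step 1 (Construction).}
Let $V$ belong to the unit ball of $X=L^1(0,T;C(\Tt^d))$. Denote by $\mathcal S(t,t')$, $t'<t$, the evolution operator of $\partial_t-\Delta+V$. By the Feynman--Kac formula, the ratio of the kernels associated with $V$ and $\tilde V$ lies between $e^{-\|V-\tilde V\|_X}$ and $e^{\|V-\tilde V\|_X}$. Define, in this order,
\begin{align*}
w_0(t)&=\mathcal S(T,t)^*1,& w(t)&=w_0(t)+\mathbf 1_{\{t<t_0\}}T^{s/2}\mathcal S(t_0,t)^*\mu,\\
\varphi_0(t)&=\mathcal S(t,0)\frac1{w(0)},&\varphi(t)&=\varphi_0(t)+\mathbf 1_{\{t>t_0\}}T^{s/2}\mathcal S(t,t_0)\Big(\frac{\varphi_0(t_0)}{w_0(t_0)}\,\mu\Big),
\end{align*}
and set $m_V=w\varphi$.

The functions $w_0$ and $\varphi_0$ are continuous and comparable to $1$. The function $m_V$ is comparable to $1+k$, and $\|\log m_V-\log m_{\tilde V}\|_\infty\le C\|V-\tilde V\|_X$. Hence, the map $V\mapsto\frac12\log m_V$ takes values of norm at most $CT$ in $X$ and has Lipschitz constant at most $CT$. For small $T$, it has a fixed point. Set $m=m_V$ and $u=-2\log w$.

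Away from $t=t_0$, parabolic regularity shows that $w$ and $\varphi$ are smooth solutions of
\[
-w_t-\Delta w+Vw=0,\qquad\varphi_t-\Delta\varphi+V\varphi=0.
\]
Since $2V=\log m$, the pair $(m,u)$ solves the MFG system there. Also, $m(\cdot,0)=1$ and $u(\cdot,T)=0$. The density is unbounded and bounded away from zero. It belongs to $L^r$, because $\int_{\Tt^d}m^r\,dx\le C\tau^{-s(r-1)/2}$ and $s(r-1)<2$.

\textbf{Step 2 (Integrability of the gradient).}
Fix a small $\eta>0$; the constants in this step may depend on it. We have $|V|\le C(1+|\log\tau|)$ and $|D\mathsf p_t|\le Ct^{-1/2}\mathsf p_{(1+\eta)t}$. Duhamel's formula gives $|Dw_0|\le C$. Since $0\le w-w_0\le Ck$, it also gives
\[
|D(w-w_0)|\le C\tau^{-1/2}k_\eta,\qquad k_\eta=T^{s/2}\mathsf p_{(1+\eta)\tau}*\mu .
\]
The two-sided Gaussian bounds imply $\mathsf p_{(1+\eta)\tau}\le C\tau^{-d\eta/2}\mathsf p_\tau^{1/(1+\eta)}$. By Jensen's inequality, $k_\eta\le C\tau^{-d\eta/2}(1+k)$.

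For $t<t_0$, $w$ is comparable to $1+k$, so $|Du|\le C\tau^{-(1+d\eta)/2}$. Outside $S_{\tau^{1/2-\eta}}$, the function $k_\eta$ is exponentially small, so $|Du|\le C$ there. For $t>t_0$, $Du$ is bounded. Therefore,
\[
\int|Du|^q\le C+C\int_0^{t_0}\tau^{-q(1+d\eta)/2+s(1/2-\eta)}\,d\tau .
\]
This is finite for small $\eta$, because $q<s+2$.

Furthermore, $mDu=-2\varphi Dw$ is integrable. Indeed, for $t<t_0$, $\varphi$ is bounded and $\|Dw(\cdot,t)\|_{L^1(\Tt^d)}\le C\tau^{-1/2}$. For $t>t_0$, $Dw$ is bounded and $\|\varphi(\cdot,t)\|_{L^1(\Tt^d)}\le C$.

\textbf{Step 3 (No source at $t=t_0$).}
We have $|u+2\log w_0|\le2\log(1+Ck)$. The right-hand side tends to zero in $L^1(\Tt^d)$ as $\tau\to0$, because it is $O(1+|\log\tau|)$ on $S_{\tau^{1/4}}$ and exponentially small elsewhere. Thus, the one-sided limits of $u(\cdot,t)$ at $t_0$ coincide in $L^1(\Tt^d)$.

By the definitions of $w$ and $\varphi$, both one-sided weak limits of $m(\cdot,t)$ at $t_0$ equal
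\[
w_0(t_0)\varphi_0(t_0)\,dx+T^{s/2}\varphi_0(t_0)\,\mu .
\]
Consequently, when we integrate by parts on $(0,t_0)$ and on $(t_0,T)$, the boundary terms at $t_0$ cancel in both equations. Hence, $(m,u)\in\mathcal C_{r,q}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADP1} B. Abdellaoui, A. Dall'Aglio, and I. Peral. Some remarks on elliptic problems with critical growth in the gradient. \emph{J. Differential Equations} 222 (2006).

\bibitem{ADP2} B. Abdellaoui, A. Dall'Aglio, and I. Peral. Regularity and nonuniqueness results for parabolic problems arising in some physical models, having natural growth in the gradient. \emph{J. Math. Pures Appl.} 90 (2008).

\bibitem{BF} M. Bardi and M. Fischer. On non-uniqueness and uniqueness of solutions in finite-horizon mean field games. \emph{ESAIM Control Optim. Calc. Var.} 25 (2019).

\bibitem{BP} G. Barles and A. Porretta. Uniqueness for unbounded solutions to stationary viscous Hamilton--Jacobi equations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 5 (2006).

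\bibitem{BSW} M. Ben-Artzi, P. Souplet, and F. Weissler. The local theory for viscous Hamilton--Jacobi equations in Lebesgue spaces. \emph{J. Math. Pures Appl.} 81 (2002).

\bibitem{BCD} E. Bru\'e, M. Colombo, and C. De Lellis. Positive solutions of transport equations and classical nonuniqueness of characteristic curves. \emph{Arch. Ration. Mech. Anal.} 240 (2021).

\bibitem{BV} T. Buckmaster and V. Vicol. Nonuniqueness of weak solutions to the Navier--Stokes equation. \emph{Ann. of Math.} 189 (2019).

\bibitem{CGPT} P. Cardaliaguet, P. J. Graber, A. Porretta, and D. Tonon. Second order mean field games with degenerate diffusion and local coupling. \emph{NoDEA} 22 (2015).

\bibitem{CLLP} P. Cardaliaguet, J.-M. Lasry, P.-L. Lions, and A. Porretta. Long time average of mean field games. \emph{Netw. Heterog. Media} 7 (2012).

\bibitem{CL} A. Cheskidov and X. Luo. Nonuniqueness of weak solutions for the transport equation at critical space regularity. \emph{Ann. PDE} 7 (2021).

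\bibitem{CM} D. Cioranescu and F. Murat. A strange term coming from nowhere. In \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.

\bibitem{CG1} M. Cirant and A. Goffi. Lipschitz regularity for viscous Hamilton--Jacobi equations with $L^p$ terms. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020).

\bibitem{CG2} M. Cirant and A. Goffi. Maximal $L^q$-regularity for parabolic Hamilton--Jacobi equations and applications to mean field games. \emph{Ann. PDE} 7 (2021).

\bibitem{CT} M. Colombo and R. Tione. Non-classical solutions of the $p$-Laplace equation. arXiv:2201.07484.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.} 170 (2009).

\bibitem{FG} R. Ferreira and D. Gomes. Existence of weak solutions to stationary mean-field games through variational inequalities. \emph{SIAM J. Math. Anal.} 50 (2018).

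\bibitem{FGM} R. Ferreira, D. Gomes, and B. Majrashi. Weak-strong uniqueness for second-order mean-field games. arXiv:2604.00681.

\bibitem{FGT} R. Ferreira, D. Gomes, and T. Tada. Existence of weak solutions to time-dependent mean-field games. \emph{Nonlinear Anal.} 212 (2021).

\bibitem{FGV} R. Ferreira, D. Gomes, and V. Voskanyan. Weak-strong uniqueness for solutions to mean-field games. arXiv:2502.20081.

\bibitem{GNP} D. Gomes, L. Nurbekyan, and M. Prazeres. One-dimensional stationary mean-field games with local coupling. \emph{Dyn. Games Appl.} 8 (2018).

\bibitem{GPV} D. Gomes, E. Pimentel, and V. Voskanyan. \emph{Regularity Theory for Mean-Field Game Systems}. Springer, 2016.

\bibitem{GM} P. J. Graber and A. R. M\'esz\'aros. On monotonicity conditions for mean field games. \emph{J. Funct. Anal.} 285 (2023).

\bibitem{HMC} M. Huang, R. Malham\'e, and P. Caines. Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle. \emph{Commun. Inf. Syst.} 6 (2006).

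\bibitem{LU} O. Ladyzhenskaya and N. Ural'tseva. \emph{Linear and Quasilinear Elliptic Equations}. Academic Press, 1968.

\bibitem{LL} J.-M. Lasry and P.-L. Lions. Mean field games. \emph{Jpn. J. Math.} 2 (2007).

\bibitem{Lu} H. L\"u. Non-uniqueness for nonlinear Fokker--Planck equations and their associated distribution-dependent SDEs. arXiv:2606.31500.

\bibitem{MS} S. Modena and L. Sz\'ekelyhidi, Jr. Non-uniqueness for the transport equation with Sobolev vector fields. \emph{Ann. PDE} 4 (2018).

\bibitem{Po} A. Porretta. Weak solutions to Fokker--Planck equations and mean field games. \emph{Arch. Ration. Mech. Anal.} 216 (2015).

\end{thebibliography}

\end{document}
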